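\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}

\title{\textbf{Modulational and asymptotic stability in $L^2$ of the multi-line solitons of the KP-II equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the KP-II equation
\[
\partial_tu+\partial_x^3u-6u\partial_xu+3\partial_x^{-1}\partial_y^2u=0,\qquad (t,x,y)\in\R\times\R^2,
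\]
near an arbitrary regular multi-line soliton. Using generalized eigenfunctions of the Lax operator, we write the solution issued from any $L^2$ perturbation as a Wronskian transform of a solution on zero background, whose $L^2$ norm is at most that of the perturbation. We deduce that every regular multi-line soliton, resonant or not, is modulationally stable and asymptotically stable under small perturbations in $L^2(\R^2)$. No further regularity, decay or orthogonality is required. To our knowledge, nonlinear stability in $L^2$ was known only for a single line soliton, under additional assumptions on the perturbation.
\end{abstract}

\tableofcontents

\section{Introduction}

A solitary wave of finite mass can often be shown to be stable by minimizing a conserved quantity. Waves that extend to infinity in the plane do not fit this scheme. Their mass is infinite, and a localized disturbance changes their position and amplitude by amounts that vary along the crest. When several crests meet, these modulations also pass through the junctions.

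We address this problem for the Kadomtsev--Petviashvili II equation
\begin{equation}\label{kp}
\partial_tu+\partial_x^3u-6u\partial_xu+3\partial_x^{-1}\partial_y^2u=0,\qquad (t,x,y)\in\R\times\R^2,
\end{equation}
with $u$ real. Its regular multi-line solitons are webs of line solitons, parametrized by the nonnegative part of a Grassmannian \cite{KW}. They include the KdV multisolitons, the X-shaped interactions and the resonant Y-shaped junctions.

We prove that all of them are stable in $L^2(\R^2)$ up to modulation. If the perturbation has small $L^2$ norm $\eps$, then at every time the solution is locally close to exact multi-line solitons, and the local errors have $\ell^2$ sum $O(\eps)$. As $t\to+\infty$, in a region containing the web, the local errors tend to zero and the spectral parameters return to their initial values.

The strategy resembles Chen's proof of scattering for the defocusing Calogero--Moser derivative NLS \cite{Chen1}. There, generalized eigenfunctions of the Lax operator, normalized at one end, define a distorted Fourier transform. The transform of the potential itself is the radiation, and a Plancherel identity controls its size. The solution is written in these variables, first for smooth data and then by approximation. We work with the heat operator $\partial_y-\partial_x^2+u$, with eigenfunctions normalized at $y=\pm\infty$. Here the radiation is itself a solution $z$ of \eqref{kp}. The main new ingredient is the Plancherel inequality $\|z\|_{L^2}\le\|v_0\|_{L^2}$, where $v_0$ is the perturbation. It holds for every web and for perturbations of any size. We derive it from a virial identity and the convexity of the logarithm of a Wronskian with respect to the potential.

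On zero background, Bourgain proved global well-posedness in $L^2$ \cite{B}. Hadac, Herr and Koch proved scattering for small critical data, and pointed to the stability of the line soliton as an outstanding problem \cite{HHK}. Chen recently obtained scattering for large localized data \cite{Chen2}. Molinet, Saut and Tzvetkov solved the Cauchy problem near a line soliton \cite{MST}.

The use of the Miura map for $L^2$ stability goes back to Merle and Vega \cite{MV}, and its $L^2$ identity for KP-II to Kenig and Martel \cite{KeM}. Mizumachi and Tzvetkov applied it to the line soliton on a cylinder \cite{MT}. In one dimension, Koch and Tataru treated multisolitons by B\"acklund transforms \cite{KT}. In the plane, Mizumachi proved modulational and asymptotic stability of the line soliton for small perturbations with additional regularity and with decay or a condition on the antiderivative \cite{M1,M2}. The work closest to ours is that of Pompili \cite{P}. He constructs the B\"acklund transform for small potentials in $\dot H^{-1/2,0}$, and obtains stability of the line soliton at $L^2$ regularity on a set of codimension one in a weighted space.

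Much less is known for multi-line solitons. Mizumachi proved linear stability of elastic two-line solitons \cite{M3}. Wu used inverse scattering, in the setting initiated in \cite{BPPP}, to obtain a uniform $L^\infty$ bound for perturbations that are small in an $L^1$-based Sobolev space \cite{Wu}. Modulational stability in $L^2$ and asymptotic stability are stated as open problems in \cite[Section 1.2]{P}. These are the two questions answered here. Unlike \cite{P}, we start from the perturbed web and remove its solitons, and we allow the radiation to lie outside $\dot H^{-1/2,0}$.

\subsection{The Lax pair and the multi-line solitons}

We write \eqref{kp} as
\begin{equation}\label{sys}
u_t+u_{xxx}-6uu_x+3n_y=0,\qquad n_x=u_y .
\end{equation}
This system says that the operators
\[
L_u=\partial_y-\partial_x^2+u,\qquad P_u=\partial_t+4\partial_x^3-6u\partial_x-3u_x-3n
\]
commute. Their formal adjoints $L_u^*$ and $-P_u^*$ are obtained by the reflection $y\mapsto-y$, $n\mapsto-n$. Wronskians are always taken in $x$. We use the following classical facts \cite{MS}.

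\begin{lemma}[Darboux, Crum]\label{darboux}
Let $(u,n)$ solve \eqref{sys}, let $\psi>0$ satisfy $L_u\psi=P_u\psi=0$, and set $p=\psi_x/\psi$. Then $(\tilde u,\tilde n)=(u-2p_x,n-2p_y)$ solves \eqref{sys}, and $L_{\tilde u}^*\psi^{-1}=P_{\tilde u}^*\psi^{-1}=0$. The operator $\partial_x-p$ intertwines $(L_u,P_u)$ with $(L_{\tilde u},P_{\tilde u})$. It maps the joint kernel of the first pair onto that of the second, with kernel $\R\psi$.

If $f_1,\dots,f_m$ are solutions with positive successive Wronskians, then $m$ such steps give the potential $u-2\partial_x^2\log\Wr(f_1,\dots,f_m)$ and send $f$ to $\Wr(f_1,\dots,f_m,f)/\Wr(f_1,\dots,f_m)$. The same holds for the adjoint pair, and at fixed time with $P_u$ omitted.
\end{lemma}

To see the surjectivity, choose any $f$ with $(\partial_x-p)f=\tilde f$. Then $L_uf=\alpha\psi$ and $P_uf=\beta\psi$, where $\alpha,\beta$ depend on $(t,y)$ and $\alpha_t=\beta_y$. Subtract from $f$ the product of $\psi$ and a primitive of $\alpha\,dy+\beta\,dt$.

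Fix $1\le N<M$ and $\kappa_1<\dots<\kappa_M$. For $I\subset[M]:=\{1,\dots,M\}$ put
\[
\theta_j=\kappa_jx+\kappa_j^2y-4\kappa_j^3t,\qquad \theta_I=\sum_{i\in I}\theta_i,\qquad\kappa_I=\sum_{i\in I}\kappa_i,\qquad d=\min_j(\kappa_{j+1}-\kappa_j).
\]
An $N$-dimensional subspace $A\subset\R^M$ is \emph{nonnegative} if it is the row space of an $N\times M$ matrix whose maximal minors $\Delta_I(A)$ are all nonnegative. Let $\M(A)=\{I:\Delta_I(A)>0\}$. The associated multi-line soliton is
\begin{equation}\label{web}
U=U_{\kappa,A}=-2\partial_x^2\log\tau,\qquad \tau=\sum_{I\in\M(A)}\Delta_I(A)\prod_{\substack{i,j\in I\\ i<j}}(\kappa_j-\kappa_i)\,e^{\theta_I}.
\end{equation}
Here $\tau$ is the Wronskian of the $N$ functions $\sum_jA_{ij}e^{\theta_j}$. So $U$ solves \eqref{sys} with $n=-2\partial_x\partial_y\log\tau$. We make no genericity assumption on $\kappa$ or $A$.

We need four facts from linear algebra.
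\begin{itemize}
\item[(F1)] For any total order on $[M]$, the set $\M(A)$ has a least and a greatest element for the componentwise order of sorted sets. For the natural order these are $\{\min\supp c\}$ and $\{\max\supp c\}$, with $c\in A\setminus\{0\}$. This is Gaussian elimination.
\item[(F2)] A $k$-dimensional subspace of $\R^M$ is nonnegative if and only if each of its vectors has at most $k-1$ changes of sign, zero entries being ignored \cite{GK}.
\item[(F3)] If the maximal minors on consecutive columns of a matrix are positive, and all maximal minors of the matrix without its last row are positive, then all its maximal minors are positive (Fekete's lemma, see \cite{Ka}).
\item[(F4)] Let $A$ be nonnegative, and let $\operatorname{rk}_A(J)$ be the rank of its columns indexed by $J$. An $N$-element set $I$ lies in $\M(A)$ if and only if $|I\cap J|\le\operatorname{rk}_A(J)$ for every interval $J$ and every complement $J$ of an interval \cite{Oh}.
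\end{itemize}

\subsection{Global well-posedness}

The next statement is due to Bourgain \cite{B} for $U=0$, and to Molinet, Saut and Tzvetkov \cite{MST} for a line soliton. The extension to webs is given in Section \ref{appwp}.

\begin{proposition}\label{wp}
Let $U$ be zero or a multi-line soliton. For every real $v_0\in L^2(\R^2)$, equation \eqref{kp} has a solution $u=U+v$ with $v\in C(\R;L^2)$ and $v(0)=v_0$, unique in the spaces of Section \ref{appwp}. The map $v_0\mapsto v$ is continuous into $C([-T,T];L^2)$ for every $T$, and it preserves $H^\infty$. If $U=0$, the $L^2$ norm is conserved.
\end{proposition}

\subsection{An explicit formula}

Our first result holds for perturbations of any size. Constants may depend on $\kappa$ throughout, and $C_\eps$ denotes a constant that also depends on an upper bound for $\eps$.

\begin{theorem}\label{formula}
Let $U=U_{\kappa,A}$, let $v_0\in L^2(\R^2)$ be real, and put $\eps=\|v_0\|_{L^2}$. Let $u$ be the solution with $u(0)=U(0)+v_0$. There are a solution $z\in C(\R;L^2)$ of \eqref{kp}, given by Proposition \ref{wp} on zero background, and a nonnegative subspace $B$ with $\M(B)\subset\M(A)$, such that $\|z(t)\|_{L^2}\le\eps$ and, for every $t\ge0$,
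\begin{equation}\label{explicit}
u(t)=z(t)-2\partial_x^2\log\sum_{I\in\M(B)}\Delta_I(B)\,e^{\theta_I+\phi_I}.
\end{equation}
The phases $\phi_I$ are continuous in $(x,y)$ and satisfy
\begin{gather}
\sup_y\|\partial_x\phi_I\|_{L^2_x}\le N\eps,\qquad\|\partial_x^2\phi_I\|_{L^2(\R^2)}\le\eps,\label{phase1}\\
|\phi_I-\phi_J|\le C_\eps\bigl(1+\eps(t+|x|+|y|)\bigr)\qquad(I,J\in\M(B)).\label{phase2}
\end{gather}
For each $t$, the functions $e^{\theta_I+\phi_I}$ belong to a Jost system for $z(t)$ in the sense of Definition \ref{jost}.
\end{theorem}

\subsection{Main result}

For $0\le\delta<d/2$, let $\mathcal S(\delta)$ be the set of functions $U_{\beta,B}(0,\cdot,\cdot)$ with $\max_j|\beta_j-\kappa_j|\le\delta$, $B$ nonnegative and $\M(B)\subset\M(A)$. This family is finite-dimensional, and $\mathcal S(0)$ contains all translates of $U(t)$. Let $Q_R(\zeta)=\zeta+[-R,R]^2$. Put $\sigma=d^2/2$, $a_0=1+\max_j|\kappa_j|$, and
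\[
X_a=x+2ay-12a^2t,\qquad \Omega_t=\bigcup_{|a|\le a_0}\{(x,y):X_a\ge\sigma t\}.
\]
For $i<j$ and $a=(\kappa_i+\kappa_j)/2$ we have
\begin{equation}\label{wall}
\theta_j-\theta_i=(\kappa_j-\kappa_i)\bigl(X_a-(\kappa_j-\kappa_i)^2t\bigr).
\end{equation}
Thus for $t>0$ the region $\Omega_t$ contains every line $\theta_i=\theta_j$ on which a soliton can lie.

\begin{theorem}\label{main}
There is $\eps_0>0$, depending only on $\kappa$, with the following property. Let $A$ be nonnegative, let $v_0\in L^2(\R^2)$ be real with $\eps:=\|v_0\|_{L^2}\le\eps_0$, and let $u$ be the solution with $u(0)=U_{\kappa,A}(0)+v_0$. Then, for every $R\ge1$:
\begin{enumerate}
\item[(i)] (Modulational stability.) With $C_R$ depending only on $R$ and $\kappa$,
\[
\sup_{t\ge0}\ \sum_{\zeta\in\mathbb Z^2}\ \inf_{U'\in\mathcal S(\eps)}\|u(t)-U'\|_{L^2(Q_R(\zeta))}^2\le C_R\,\eps^2 .
\]
\item[(ii)] (Asymptotic stability.)
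\[
\lim_{t\to+\infty}\ \sup_{\zeta\in\Omega_t}\ \inf_{U'\in\mathcal S(0)}\|u(t)-U'\|_{L^2(Q_R(\zeta))}=0 .
\]
\item[(iii)] (No soliton leaves $\Omega_t$.) $\displaystyle\limsup_{t\to+\infty}\|u(t)\|_{L^2(\R^2\setminus\Omega_t)}\le\eps$.
\end{enumerate}
\end{theorem}

\begin{remark}
The squares in (i) overlap and cover the plane. So (i) provides a profile, with parameters that vary from square to square, which is $O(\eps)$-close to $u(t)$ in $L^2(\R^2)$. It also shows that the solitons chosen on neighbouring squares agree up to square-summable errors. Modulation cannot be avoided, since even the line soliton is not orbitally stable \cite{M1}. Negative times follow from the symmetry $(t,x,y)\mapsto(-t,-x,y)$.
\end{remark}

\begin{remark}
We do not derive modulation equations, as Mizumachi does for one line soliton \cite{M1,M2}. Our control of the position of the web is \eqref{phase2}. We also leave open whether Theorem \ref{main} has an analogue for large perturbations, for which we prove only Theorem \ref{formula}.
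\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec2} studies generalized eigenfunctions of $L^2$ potentials, defines the radiation, and proves the Plancherel inequality. Section \ref{sec3} inverts this construction and proves Theorem \ref{formula}. Theorem \ref{main} is proved in Section \ref{sec4}. Appendix \ref{app} contains the well-posedness theory and some auxiliary estimates.

\section{Preliminaries}\label{sec2}

Time is fixed in this section.

\subsection{Generalized eigenfunctions}

The following definition describes the Wronskians of $M$ positive solutions of $L_z\chi=0$ that behave like the exponentials $e^{\theta_j}$. We write $Kj$ for $K\cup\{j\}$, and $W_j,w_j$ when $I=\{j\}$.

\begin{definition}\label{jost}
A \emph{Jost system} for a real $z\in L^2(\R^2)$ is a family of positive continuous functions $(W_I)_{I\subset[M]}$, with $W_\emptyset=1$, such that
\[
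w_I=\partial_x\log W_I-\kappa_I,\qquad z_I=z-2\partial_xw_I
\]
have the following properties.
\begin{itemize}
\item[(J1)] $w_I\in L^\infty_yL^2_x$ and $\partial_xw_I\in L^2(\R^2)$.
\item[(J2)] For $j\notin K$, the function $\varphi=\log(W_{Kj}/W_K)$ solves $\varphi_y=\varphi_{xx}+\varphi_x^2-z_K$.
\item[(J3)] For $i<j$ outside $K$, $\ \dfrac{W_{Kij}W_K}{W_{Ki}W_{Kj}}=\kappa_j-\kappa_i+w_{Kj}-w_{Ki}$.
\end{itemize}
\end{definition}

For positive Wronskians of smooth solutions, (J2) is Lemma \ref{darboux} and (J3) is Sylvester's identity. The definition is invariant under translations and under $W_I\mapsto W_I\prod_{i\in I}c_i$ with $c_i>0$.

\begin{proposition}[Plancherel identity]\label{bounds}
Let $(W_I)$ be a Jost system for $z$, and let $\eps=\|z\|_{L^2}$. Then
\begin{equation}\label{b1}
\|z_I\|_{L^2}=\eps,\qquad\|\partial_xw_I\|_{L^2}\le\eps,\qquad\sup_y\|w_I\|_{L^2_x}\le|I|\eps,\qquad\|w_I\|_{L^6}\le C\eps .
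\end{equation}
Moreover, $\phi_I=\log W_I-\theta_I$ satisfies
\begin{gather}
|\phi_I(\zeta)-\phi_I(\zeta')|\le C(\eps+\eps^2)\bigl(|\zeta-\zeta'|^{1/4}+|\zeta-\zeta'|^{1/2}\bigr),\label{b2}\\
\Bigl|\phi_I-\sum_{i\in I}\phi_i\Bigr|\le C_\eps .\label{b3}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: energy identity.} Let $j\notin K$ and $w=w_{Kj}-w_K$. By (J2) and $z_{Kj}=z_K-2w_x$,
\begin{equation}\label{burgers}
w_y=\partial_x\bigl(w_x+2\kappa_jw+w^2-z_K\bigr)=\partial_x\bigl(-w_x+2\kappa_jw+w^2-z_{Kj}\bigr).
\end{equation}
Locally in $y$ we have $w\in L^2_yH^1_x$ and $w_y\in L^2_yH^{-1}_x$. Hence $w$ is continuous with values in $L^2_x$, and
\begin{equation}\label{energy}
2\frac{d}{dy}\|w\|_{L^2_x}^2=\int(z_K^2-z_{Kj}^2)\,dx .
\end{equation}
In particular $\|w(y)\|_{L^2_x}$ has limits as $y\to\pm\infty$.

\textbf{Step 2: both limits vanish.} Let $\eta_\delta(w)=2\delta(\sqrt{\delta^2+w^2}-\delta)$. Then $0<\eta_\delta''\le2$ and $\eta_\delta(w)\le w^2$, while $\eta_\delta(w)\ge w^2/2$ for $|w|\le\delta$. The second form of \eqref{burgers} gives
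\[
-\frac d{dy}\int\eta_\delta(w)\,dx=-\int\eta_\delta''(w)(w_x^2+w_xz_{Kj})\,dx\le\frac12\int z_{Kj}^2\,dx .
\]
Along some sequence $y_\nu\to-\infty$ we have $\|w_x(y_\nu)\|_{L^2_x}\to0$, and hence $\|w(y_\nu)\|_{L^\infty_x}\to0$. So for every $y_1$,
\[
\lim_{y\to-\infty}\|w(y)\|_{L^2_x}^2\le2\int\eta_\delta(w(x,y_1))\,dx+\iint_{y<y_1}z_{Kj}^2 .
\]
Let $\delta\to0$ and then $y_1\to-\infty$. The limit at $-\infty$ is therefore zero. The first form of \eqref{burgers} gives the same at $+\infty$.

Now \eqref{energy} yields $\|z_{Kj}\|_{L^2}=\|z_K\|_{L^2}$ and $2\|w(y)\|^2_{L^2_x}\le\|z_K\|_{L^2}^2$. The first three statements of \eqref{b1} follow by induction on $|I|$. The last follows from $\|w\|_{L^6_x}^6\le\|w\|_{L^2_x}^4\|w_x\|_{L^2_x}^2$.

\textbf{Step 3: the phases.} The function $\phi=\phi_{Kj}-\phi_K$ satisfies $\phi_x=w$ and $\phi_y=w_x+2\kappa_jw+w^2-z_K$. The first relation gives $|\phi(x,y)-\phi(x',y)|\le\eps|x-x'|^{1/2}$. Averaging the second over an $x$-interval of length $\ell$, we get for $h>0$
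\[
|\phi(x,y+h)-\phi(x,y)|\le C\bigl(\eps\ell^{1/2}+\eps h^{1/2}\ell^{-1/2}+\eps h\ell^{-1/2}+\eps^2h\ell^{-1}\bigr).
\]
The choice $\ell=\max(h,h^{1/2})$ proves \eqref{b2}.

On any horizontal segment of length $C(1+\eps^2)$, the right side of (J3) has mean between $d/2$ and a constant. The logarithm of the left side has oscillation at most $C_\eps$ on that segment. This logarithm is therefore bounded by $C_\eps$, and \eqref{b3} follows by induction on $|I|$.
\end{proof}

Jost systems are stable under weak convergence of the potential.

\begin{lemma}\label{compact}
Let $z^\nu\rightharpoonup z$ in $L^2$, and let $(W_I^\nu)$ be Jost systems for $z^\nu$ such that $\log W_j^\nu(0,0)$ is bounded for each $j$. Along a subsequence, $\log W_I^\nu\to\log W_I$ locally uniformly and $w_I^\nu\to w_I$ in $L^2_{\rm loc}$, where $(W_I)$ is a Jost system for $z$.
\end{lemma}

\begin{proof}
Locally uniform convergence follows from \eqref{b2}, \eqref{b3} and the Arzel\`a--Ascoli theorem. Interpolation with the bound on $\partial_xw_I^\nu$ gives the convergence of $w_I^\nu$. Properties (J1)--(J3) then pass to the limit.
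\end{proof}

\subsection{The radiation and the Plancherel inequality}\label{radiation}

The subspaces $A\cap\{c_1=\dots=c_l=0\}$ are nonnegative, as the reduced echelon form shows. So are the subspaces $A+\operatorname{span}(e_1,\dots,e_l)$. This follows from the first statement applied to $A^\perp$, which becomes nonnegative when the signs of the coordinates are alternated. We can thus fix a complete flag $F_0\subset F_1\subset\dots\subset F_M$ of nonnegative subspaces with $\dim F_k=k$ and $F_N=A$.

Choose linear combinations $f_1,\dots,f_M$ of the $e^{\theta_j}$ such that the coefficient vectors of $f_1,\dots,f_k$ span $F_k$, and $\tau_k=\Wr(f_1,\dots,f_k)>0$. Put $\tau_0=1$ and
\[
g_m=\pm\frac{\Wr(f_1,\dots,\widehat{f_{N+1-m}},\dots,f_N)}{\tau_N}\quad(m\le N),\qquad h_m=\frac{\Wr(f_1,\dots,f_N,f_{N+m})}{\tau_N}\quad(m\le M-N).
\]
The $h_m$ solve the Lax pair for $U$, and the $g_m$ solve the adjoint pair. By Jacobi's identity, for suitable signs, $\Wr(g_1,\dots,g_m)=\tau_{N-m}/\tau_N$ and $\Wr(h_1,\dots,h_m)=\tau_{N+m}/\tau_N$.

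Let $v\in C_c^\infty(\R^2)$ be supported in $|y|<y_*$, and let $u=U+v$. Among functions of at most exponential growth in $x$, define $g_m^v$ and $h_m^v$ by
\[
L_u^*g_m^v=0,\quad g_m^v=g_m\ \text{ for }y\ge y_*,\qquad\qquad L_uh_m^v=0,\quad h_m^v=h_m\ \text{ for }y\le-y_* .
\]
Set
\begin{equation}\label{mu}
\mu_{N-m}^v=\Wr(g_1^v,\dots,g_m^v),\qquad\mu_N^v=1,\qquad\mu_{N+m}^v=\Wr(h_1^v,\dots,h_m^v).
\end{equation}
We call a function \emph{negligible} if it decays, with all its derivatives, faster than every exponential as $|x|\to\infty$, locally uniformly in $y$. The differences $g_m^v-g_m$ and $h_m^v-h_m$ are negligible, since they solve heat equations with bounded potential and compactly supported source.

\begin{lemma}\label{convex}
Each $\mu_k^v$ is positive, and $\log(\mu_k^v/\mu_k^0)$ is negligible. For every $(x,y)$, the map $v\mapsto\log\mu_k^v(x,y)$ is convex.
\end{lemma}

\begin{proof}
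By reflection in $y$ we may assume $k=N-m<N$, and we may take $y<y_*$. Let $\mathsf b^1,\dots,\mathsf b^m$ be independent Brownian motions with generator $\partial_x^2$, started at $x_1<\dots<x_m$. Represent each $g_i^v(x_l,y)$ by the Feynman--Kac formula. As in Karlin and McGregor \cite{KMG}, exchanging two paths at their first meeting shows that colliding paths cancel in the determinant. Hence
\[
\det\bigl(g_i^v(x_l,y)\bigr)=\mathbb E\Bigl[\mathbf 1_{\text{no collision}}\det\bigl(g_i(\mathsf b^l_{y_*-y},y_*)\bigr)\exp\Bigl(-\sum_l\int_0^{y_*-y}(U+v)(\mathsf b_s^l,y+s)\,ds\Bigr)\Bigr].
\]
The determinant under the expectation is positive on ordered points, because the successive Wronskians of the $g_i$ are positive \cite{Ka}. So $\det(g_i^v(x_l,y))/\det(g_i(x_l,y))$ is the mean of $\exp(-\sum_l\int v)$ under a probability measure that does not depend on $v$.

This ratio lies between the two numbers $\exp(\pm m\int\|v\|_{L^\infty_x}dy)$, and its logarithm is convex in $v$ by H\"older's inequality. Letting $x_l\to x$ gives positivity and convexity of the logarithm for $\mu_k^v/\mu_k^0$. Finally, $\mu_k^v-\mu_k^0$ is negligible, and $1/\mu_k^0$ and its derivatives grow at most exponentially.
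\end{proof}

We can now define
\begin{equation}\label{chain}
u_k=u-2\partial_x^2\log\mu_k^v,\qquad\psi_k=\mu_k^v/\mu_{k-1}^v,\qquad p_k=\partial_x\log\psi_k .
\end{equation}
By Lemma \ref{darboux}, $L_{u_{k-1}}\psi_k=0$ and $L_{u_k}^*\psi_k^{-1}=0$, with $u_k=u_{k-1}-2\partial_xp_k$ and $u_N=u$. A superscript $0$ will mark the objects obtained for $v=0$. Since $\tau_0$ and $\tau_M$ are pure exponentials, $u_0^0=u_M^0=0$. We call $z:=u_0$ the \emph{radiation} of $v$, and we also write $z':=u_M$. Both are negligible.

\begin{proposition}[Plancherel inequality]\label{plancherel}
We have $\|z\|_{L^2(\R^2)}\le\|v\|_{L^2(\R^2)}$ and $\|z'\|_{L^2(\R^2)}\le\|v\|_{L^2(\R^2)}$.
\end{proposition}

\begin{proof}
We treat $z$. The proof for $z'$ is its reflection in $y$. Let $s_k=\partial_y\log\psi_k$. The equation for $\psi_k$ and $\partial_yp_k=\partial_xs_k$ give
\[
s_k=p_k^2-\tfrac12(u_{k-1}+u_k),\qquad\partial_y(p_k^2)=\partial_x\bigl(2p_ks_k-\tfrac23p_k^3\bigr)+\tfrac12(u_{k-1}^2-u_k^2).
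\]
Consider the functions
\[
\mathfrak d(y)=\int\log\frac{\mu_0^v}{\mu_0^0}\,dx=-\sum_{k\le N}\int\log\frac{\psi_k}{\psi_k^0}\,dx,\qquad\mathfrak e(y)=\sum_{k\le N}\int\bigl(p_k^2-(p_k^0)^2\bigr)\,dx .
\]
They vanish for $y\ge y_*$. We subtract the identities for $v=0$, and use $\int(u_k-u_k^0)\,dx=\int v\,dx$ together with Lemma \ref{convex}. This gives
\[
\mathfrak d'=N\int v\,dx-\mathfrak e,\qquad2\mathfrak e'=\int(z^2-v^2-2Uv)\,dx .
\]
Integrating twice, we obtain for every $y_0$ the virial identity
\begin{equation}\label{virial}
\iint(y-y_0)_+(v^2-z^2)=2\,\mathfrak d(y_0)+2N\iint_{y>y_0}v-2\iint(y-y_0)_+Uv .
\end{equation}
By Lemma \ref{convex}, the right side is convex in $v$.

Let $\Gamma(s)$ be the left side of \eqref{virial} with $v$ replaced by $sv$. Then $\Gamma$ is convex, $\Gamma(0)=0$, and clearly $\Gamma(s)\le Cs^2$. For $s>0$, convexity gives $0\le\Gamma(-s)+s\Gamma(1)$, so $\Gamma(1)\ge-Cs$. Hence $\Gamma(1)\ge0$, that is,
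\[
\iint(y-y_0)_+z^2\le\iint(y-y_0)_+v^2 .
\]
Divide by $|y_0|$, let $y_0\to-\infty$, and apply Fatou's lemma.
\end{proof}

\section{Spectral representation of the solution}\label{sec3}

\subsection{Recovering the potential from its radiation}

We keep the setting of Section \ref{radiation}. Let
\[
\mathcal K_k=(\partial_x-p_k)\cdots(\partial_x-p_1),\qquad E_k=\{f:\ L_zf=0,\ \mathcal K_kf=0\},\qquad E=E_M .
\]
By Lemma \ref{darboux}, $E_k$ has dimension $k$, and the Wronskian of any basis is a nonzero constant times $\psi_1\cdots\psi_k$. In particular, restriction to a horizontal line is injective on $E$. We now look for a basis of $E$ made of perturbed exponentials. It is a principal system in the sense of the theory of disconjugate equations \cite{Co}.

\begin{proposition}\label{static}
The space $E$ has a basis $\chi_1,\dots,\chi_M$ with the following properties.
\begin{enumerate}
\item[(a)] The Wronskians $W_I=\Wr(\chi_i:i\in I)$, taken in increasing order of the indices, form a Jost system for $z$. Also $|\partial_x^r\chi_j(x,0)|\le C(v,r)e^{\kappa_jx}$.
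\item[(b)] In this basis each $E_k$ is a nonnegative subspace $B_k\subset\R^M$, and $B:=B_N$ satisfies $\M(B)\subset\M(A)$.
\item[(c)] $U+v=z-2\partial_x^2\log\sum_I\Delta_I(B)W_I$, and $\int_x^{x+1}|p_k|\le C(1+\|v\|_{L^2})$ on every horizontal line.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: asymptotics in $x$.} The coefficients of $\mathcal K_k-\mathcal K_k^0$ are negligible, and $\mathcal K_M^0=\prod_j(\partial_x-\kappa_j)$. By variation of constants, there are isomorphisms $c^\pm:E\to\R^M$ such that $f-\sum_jc_j^\pm(f)e^{\theta_j}$ is negligible at $x=\pm\infty$. They do not depend on $y$, since $L_zf=0$ and $z$ is negligible.

The function $\mathcal K_k^0(\sum_jc_je^{\theta_j})$ is a quotient of exponential sums. Hence
\begin{equation}\label{quot}
\text{if it decays faster than every exponential at one end of a horizontal line, then }c\in F_k .
\end{equation}
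In particular $c^\pm(E_k)=F_k$. For $f\ne0$, put $j_+(f)=\max\supp c^+(f)$ and $j_-(f)=\min\supp c^-(f)$.

\textbf{Step 2: a rule of signs.} We claim that on each horizontal line the number $Z(f)$ of zeros of $f$, counted with multiplicity, satisfies
\begin{equation}\label{descartes}
Z(f)\le j_+(f)-j_-(f).
\end{equation}
Let $S_l^+$ and $S_l^-$ be the greatest and least elements of $\M(F_l)$. By (F1) they increase with $l$. Write $S_l^\pm=S_{l-1}^\pm\cup\{i_l^\pm\}$. Then $\psi_l$ is asymptotic to a positive multiple of $\exp(\kappa_{i_l^\pm}x)$ as $x\to\pm\infty$.

Let $k$ be least with $f\in E_k$. Then $j_\pm\in S_k^\pm$. The functions $f^{(l)}=\mathcal K_lf$ satisfy $f^{(l)}=\psi_l\,\partial_x(f^{(l-1)}/\psi_l)$, and $f^{(k-1)}$ is a nonzero multiple of $\psi_k$. The quotient $f^{(l-1)}/\psi_l$ tends to zero at $+\infty$ if $i_l^+>j_+$, and at $-\infty$ if $i_l^-<j_-$. Neither can happen for $l=k$. We apply Rolle's theorem $k-1$ times, counting these zeros at infinity, and get
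\[
Z(f)+\#\{i\in S_k^+:i>j_+\}+\#\{i\in S_k^-:i<j_-\}\le k-1 .
\]
If $j_+$ is the $r$-th smallest element of $S_k^+$ and $j_-$ is the $r'$-th smallest of $S_k^-$, this reads $Z(f)\le r-r'$. By (F1), $j_-$ is at most the $r'$-th element of $S_k^+$, which is at most $j_+-(r-r')$. This proves \eqref{descartes}.

\textbf{Step 3: the basis.} The conditions $j_+\le j\le j_-$ are $M-1$ linear equations, so they have a nonzero solution $\chi_j\in E$. By \eqref{descartes}, $j_\pm(\chi_j)=j$ and $\chi_j$ has no zero. We take it positive. The $\chi_j$ form a basis, and for $f=\sum b_j\chi_j$,
\begin{equation}\label{supports}
j_-(f)=\min\supp b,\qquad j_+(f)=\max\supp b .
\end{equation}
At both ends of each horizontal line, $W_Ie^{-\theta_I}$ converges exponentially fast to a positive constant, with derivatives and locally uniformly in $y$. If $I$ is an interval, then $W_I$ has no zero, by \eqref{descartes} and \eqref{supports}. So it is positive. By (F3) and induction on $|I|$, all $W_I$ are positive. Thus (J2) and (J3) hold, and each $w_I$ decays exponentially in $x$.

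To prove (J1), take a maximal chain $\emptyset=I_0\subset\dots\subset I_M=[M]$. Identity \eqref{energy} holds at each step, because of the exponential decay. Since $z_{[M]}=z'$, summing gives
\[
2\frac d{dy}\sum_l\|w_{I_l}-w_{I_{l-1}}\|_{L^2_x}^2=\int(z^2-z'^2)\,dx .
\]
By Proposition \ref{plancherel} the right side is integrable in $y$. So every $w_{I_l}$ lies in $L^\infty_yL^2_x$. Then \eqref{energy} shows, successively, that every $z_{I_l}$ lies in $L^2$. This proves (a).

\textbf{Step 4: nonnegativity.} At $x=-2\kappa_jy$ we have $\theta_i-\theta_j=(\kappa_i-\kappa_j)^2y+O(1)$. By \eqref{b2}, $\chi_i/\chi_j\to0$ along this line as $y\to-\infty$, for $i\ne j$. So for very negative $y$, the function $\sum b_j\chi_j$ has at least as many zeros in $x$ as $b$ has changes of sign. By Rolle's theorem, a nonzero element of $E_k$ has at most $k-1$ zeros. Hence $B_k$ is nonnegative by (F2).

The Cauchy--Binet formula now gives $\psi_1\cdots\psi_k=\text{const}\cdot\sum_I\Delta_I(B_k)W_I$. For $k=N$ this is the formula in (c). It also shows that $p_1+\dots+p_k$ is a convex combination of the functions $\kappa_I+w_I$. The bound in (c) follows from \eqref{b1} and Proposition \ref{plancherel}.

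\textbf{Step 5: the inclusion $\M(B)\subset\M(A)$.} Let $J$ be an interval, and let $\R^J$ be the set of vectors supported in $J$. For $y\ge y_*$ we have $z=0$ and $\mathcal K_N=\mathcal K_N^0$. So $c^+=c^-$ on $E_N$, and \eqref{supports} gives
\begin{equation}\label{dim1}
\dim(B\cap\R^J)\ge\dim(A\cap\R^J).
\end{equation}
On the line $y=-y_*$ we have $p_k=p_k^0$ for $k>N$. Hence, for $f\in E$, there is $c\in\R^M$ with $\mathcal K_Nf=\mathcal K_N^0(\sum c_je^{\theta_j})$ on this line. By \eqref{quot}, $c-c^\pm(f)\in A$, and so $c^+(f)-c^-(f)\in A$.

Thus for $\ell\in A^\perp\cap\R^J$, the linear forms $\ell\cdot c^+$ and $\ell\cdot c^-$ on $E$ coincide. This form vanishes on $E_N$. The first expression shows that it vanishes on $\chi_j$ for $j<\min J$, and the second that it does so for $j>\max J$. Hence
\begin{equation}\label{dim2}
\dim(B^\perp\cap\R^J)\ge\dim(A^\perp\cap\R^J).
\end{equation}
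Inequalities \eqref{dim1} and \eqref{dim2} say that $\operatorname{rk}_B\le\operatorname{rk}_A$ on $[M]\setminus J$ and on $J$, respectively. We conclude by (F4).
\end{proof}

\subsection{The explicit formula}

Compact support is lost as soon as $t>0$. However, $v(t)$ still decays very fast in every direction except that of the negative $x$-axis. This is enough to normalize the eigenfunctions at $y=\pm\infty$.

\begin{proposition}\label{smooth}
Theorem \ref{formula} holds if $v_0=\partial_x\varphi$ with $\varphi\in C_c^\infty(\R^2)$.
\end{proposition}

\begin{proof}
We work on an arbitrary interval $0\le t\le T$. In Steps 1--4 the constants may depend on $T$, $A$ and $v_0$.

\textbf{Step 1: time-dependent eigenfunctions.} Choose $\gamma_0$ such that the $g_m$ and their derivatives are $O(e^{\gamma_0(|x|+|y|)})$. Let $\mathcal G$ be the space of smooth $F(x,y)$ such that $e^{\gamma x+\lambda y}\partial^\alpha F$ is bounded on each half-plane $y\ge y_0$, for all $\gamma>\gamma_0$, $\lambda\in\R$ and $\alpha$. The product of $g_m$ with a function satisfying \eqref{decay} lies in $\mathcal G$. To check this, treat the region $x\ge-\lambda|y|/2$ and its complement separately, with $\lambda$ large in \eqref{decay}.

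The potential $u$ is bounded with all its derivatives, and $L_u^*e^{-\gamma x-\lambda y}\ge e^{-\gamma x-\lambda y}$ for large $\lambda$. By Duhamel's formula from $y=+\infty$, the maximum principle and differentiation of the equation, $L_u^*$ is an isomorphism of $\mathcal G$. Its inverse depends smoothly on $u\in C_b^\infty$. By Lemma \ref{lemdecay} we may define
\[
g_m^v=g_m-(L_u^*)^{-1}(vg_m),
\]
which is $C^1$ in $t$ and solves $L_u^*g_m^v=0$. The function
\[
P_u^*g_m^v=P_u^*(g_m^v-g_m)+(P_u^*-P_U^*)g_m
\]
belongs to $\mathcal G$, and it is annihilated by $L_u^*$ because $L_u^*$ and $P_u^*$ commute. So it vanishes. Reflection in $y$ gives solutions $h_m^v$ of $L_uh=P_uh=0$. Define $\mu_k^v$ by \eqref{mu}. At $t=0$ these are the functions of Section \ref{radiation}.

\textbf{Step 2: approximation at fixed time.} Fix $t$ and let $v^\nu=\rho(\cdot/\nu)v(t)$, where $\rho\in C_c^\infty$ is a cutoff equal to $1$ near the origin. Then $v^\nu\to v(t)$ in $L^2$ and in $C_b^\infty$, and $v^\nu g_m\to v(t)g_m$ in $\mathcal G$. Hence $\mu_k^{v^\nu}\to\mu_k^v$ in $C^\infty_{\rm loc}$.

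By Proposition \ref{static}(c), on each horizontal line the limit $\mu_k^v$ is either positive or identically zero. It is positive, since $\mu_k^v/\mu_k^0\to1$ as $x\to+\infty$. So \eqref{chain} defines $u_k$, $\psi_k$, $p_k$ and $z=u_0$ for $0\le t\le T$. By Lemma \ref{darboux}, each $u_k$ solves \eqref{sys} with some $n_k$, where $n_k=n_{k-1}-2\partial_yp_k$.

The bound of Proposition \ref{static}(c) passes to the limit. We apply Lemma \ref{positive} repeatedly, starting from $u_N=u$. It shows that $p_k$, $u_k$ and $n_k$ are bounded on $[0,T]\times\R^2$, with all their spatial derivatives.

The radiations of $v^\nu$ converge to $z(t)$ locally, and weakly in $L^2$. So $\|z(t)\|_{L^2}\le\|v(t)\|_{L^2}$. Normalize the bases $\chi_j^\nu$ of Proposition \ref{static} to equal $1$ at the origin. By Lemma \ref{compact} and parabolic regularity, a subsequence converges in $C^\infty_{\rm loc}$. The limits $\tilde\chi_j$ solve $L_{z(t)}f=\mathcal K_Mf=0$, and their Wronskians form a Jost system for $z(t)$.

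\textbf{Step 3: $z$ is the solution of Proposition \ref{wp}.} Let $\tilde z\in C(\R;H^\infty)$ be a solution on zero background, and let $r=z-\tilde z$. Then $r$ is bounded in $L^2$, $r_x$ is bounded in $L^\infty$, and
\[
\partial_x\bigl(r_t+r_{xxx}-3\partial_x((z+\tilde z)r)\bigr)+3r_{yy}=0 .
\]
Taking the Fourier transform for $\xi\ne0$ gives the Duhamel form of this equation. Mollification in $x$ and Friedrichs' lemma then give
\[
\frac d{dt}\|r\|_{L^2}^2=3\iint(z+\tilde z)_xr^2=6\iint z_xr^2\le C\|r\|_{L^2}^2,
\]
with $C$ independent of $\tilde z$. Let $\tilde z(0)\to z(0)$ in $L^2$. It follows that $z$ is the solution of Proposition \ref{wp} with datum $z(0)$. In particular $\|z(t)\|_{L^2}=\|z(0)\|_{L^2}\le\eps$, by Proposition \ref{plancherel}.

\textbf{Step 4: a basis valid for all times.} By Lemma \ref{darboux}, the solutions of $L_zf=P_zf=\mathcal K_kf=0$ on $[0,T]\times\R^2$ form a space $E_k$ of dimension $k$. Let $\chi_j\in E_M$ be the element equal at $t=0$ to the function of Proposition \ref{static}, normalized by $\chi_j(0,0,0)=1$. The coordinates of $E_N$ in this basis form the subspace $B$ of that proposition. So
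\[
u=z-2\partial_x^2\log\sum_I\Delta_I(B)W_I,\qquad W_I=\Wr(\chi_i:i\in I),
\]
for all $t\in[0,T]$.

The equations $P_zf=\mathcal K_Mf=0$ give a linear ODE in $t$ for the vector $(f,\dots,\partial_x^{M-1}f)$. Its coefficients are bounded, by Step 2. Proposition \ref{static}(a) therefore gives $|\chi_j(t,x,0)|\le Ce^{\kappa_jx}$ for all $x$. At a fixed time, $\chi_j(t)$ is a nonzero linear combination of the $\tilde\chi_i$, and $\log\tilde\chi_i(x,0)=\kappa_ix+o(|x|)$ by \eqref{b2}. Hence $\chi_j(t)$ is a multiple of $\tilde\chi_j$. The factor is positive, by continuity in $t$. So $(W_I(t))$ is a Jost system for $z(t)$. With $\phi_I=\log W_I-\theta_I$, we obtain \eqref{explicit}, and \eqref{phase1} follows from \eqref{b1}.

\textbf{Step 5: the phases.} Let $p=\kappa_j+w_j$ and $s=\kappa_j^2+\partial_y\phi_j$. Inserting $z=p_x+p^2-s$ in $P_z\chi_j=0$, we find
\[
\partial_t\phi_j=3n_0-\partial_x^2w_j-3\partial_x\partial_y\phi_j+2(p^3-\kappa_j^3)-6(ps-\kappa_j^3).
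\]
The term $3n_0$ cancels in $\partial_t(\phi_j-\phi_1)$. Test the other terms against a fixed bump function of $(x,y)$. By \eqref{b1} and (J2), the result is at most $C\eps(1+\eps)^2$. Integrating in time and using \eqref{b2}, we get
\begin{equation}\label{phase3}
|\phi_j-\phi_1|\le C\eps(1+\eps)^2(1+t+|x|+|y|),
\end{equation}
where $C$ depends only on $\kappa$. Together with \eqref{b3}, this gives \eqref{phase2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Choose $v_0^\nu\in\partial_xC_c^\infty$ converging to $v_0$ in $L^2$. Let $u^\nu,z^\nu,B^\nu,\chi_j^\nu$ be given by Proposition \ref{smooth}. Along a subsequence, $z^\nu(0)\rightharpoonup z_0$ in $L^2$, and $B^\nu\to B$ in the Grassmannian. Then $\|z_0\|_{L^2}\le\eps$, the subspace $B$ is nonnegative, and $\M(B)\subset\M(A)$. Let $z$ be the solution on zero background with datum $z_0$.

Fix $t\ge0$. We have $u^\nu(t)-u(t)\to0$ in $L^2$ by Proposition \ref{wp}, and $z^\nu(t)\rightharpoonup z(t)$ by Lemma \ref{weak}. Multiply all the $\chi_j^\nu(t)$ by one positive constant, so that $\phi_1^\nu(t,0,0)=0$. This does not affect \eqref{explicit} or \eqref{phase2}. By \eqref{phase3} and Lemma \ref{compact}, along a further subsequence the Jost systems converge to a Jost system for $z(t)$. Formula \eqref{explicit} passes to the limit in the sense of distributions, and \eqref{phase2} passes to the limit pointwise. Finally, \eqref{phase1} follows from \eqref{b1}.
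\end{proof}

\section{Proof of the main theorem}\label{sec4}

For a Jost system $(W_I)$ and a nonnegative $B$, the weights $\pi_I=\Delta_I(B)W_I/\sum_J\Delta_J(B)W_J$ form a probability vector, and
\begin{equation}\label{variance}
\partial_x^2\log\sum_I\Delta_I(B)W_I=\sum_I\pi_I\,\partial_xw_I+\Var_\pi(\kappa_I+w_I).
\end{equation}

\subsection{A sufficient condition for local closeness}

\begin{lemma}\label{local}
Let $(W_I)$ be a Jost system for $z$ with $\|z\|_{L^2}\le1$. Let $B$ be nonnegative with $\M(B)\subset\M(A)$, and let $u=z-2\partial_x^2\log\sum_I\Delta_I(B)W_I$. Let $Q=Q_R(\zeta)$ and $\max_j|\beta_j-\kappa_j|\le\delta\le d/4$. Set
\[
e=\|z\|_{L^2(Q)}+\sum_{I\subset[M]}\|\partial_xw_I\|_{L^2(Q)}+\sum_j\|\kappa_j+w_j-\beta_j\|_{L^2(Q)} .
\]
Then there is $U'\in\mathcal S(\delta)$ with $\|u-U'\|_{L^2(Q)}\le C_Re$.
\end{lemma}

\begin{proof}
All norms are taken on $Q$. Let $\tilde W_I$ be the Wronskians of the functions $c_je^{\beta_jx+\beta_j^2y}$, with $c_j>0$ to be chosen. Put $r_I=\log(W_I/\tilde W_I)$. Then $\|\partial_x^2r_I\|_{L^2}\le e$, and $\|\partial_xr_I\|_{L^\infty_yL^2_x}\le C_R$ by \eqref{b1}. We claim that
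\begin{equation}\label{claim}
\|r_I\|_{L^2}+\|\partial_xr_I\|_{L^2}\le C_Re .
\end{equation}
For $I=\{j\}$ we have $\partial_xr_j=\kappa_j+w_j-\beta_j$, and (J2) gives
\[
\partial_yr_j=\partial_x^2r_j+(\kappa_j+w_j+\beta_j)\partial_xr_j-z .
\]
So $\|\partial_yr_j\|_{L^1}\le C_Re$, and the mean of $r_j$ in $x$ varies by at most $C_Re$. Choose $c_j$ so that this mean vanishes for one value of $y$. Poincar\'e's inequality gives \eqref{claim}.

For larger sets we use induction. Put $\varrho=r_{Kij}+r_K-r_{Ki}-r_{Kj}$. Dividing (J3) by the same identity for $\tilde W$, we get
\[
e^\varrho=1+\frac{\partial_x(r_{Kj}-r_{Ki})}{\beta_j-\beta_i}.
\]
By \eqref{b3}, $\varrho$ is bounded, so $|\varrho|\le C|e^\varrho-1|$. Hence $\|r_{Kij}\|_{L^2}\le C_Re$. Interpolation with the bound on $\partial_x^2r_{Kij}$ completes the proof of \eqref{claim}.

Let $U'=-2\partial_x^2\log\sum_I\Delta_I(B)\tilde W_I$, which belongs to $\mathcal S(\delta)$. The weights $\pi_I$ are Lipschitz functions of $(\log W_J)_J$, with a constant independent of $B$. So \eqref{variance} gives
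\[
|u-U'|\le|z|+C\sum_I\bigl(|r_I|+|\partial_xr_I|+|\partial_xr_I|^2+|\partial_x^2r_I|\bigr).
\]
It remains to note that $\|(\partial_xr_I)^2\|_{L^2}\le\|\partial_xr_I\|_{L^\infty_yL^2_x}\|\partial_xr_I\|_{L^2_yL^\infty_x}\le C_Re$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\eps_0\le\min(1,d/4)$. Let $z$, $B$ and $W_I=e^{\theta_I+\phi_I}$ be given by Theorem \ref{formula}.

\textbf{Proof of (i).} Fix $t$ and $Q=Q_R(\zeta)$. Let $\rho$ be a translate of a fixed smooth function of $x$ with $0\le\rho\le1$ and $\int\rho=1$, supported in the horizontal side of $Q$. Put $m_j(y)=\int\rho\,(\kappa_j+w_j)\,dx$. Then $|m_j-\kappa_j|\le\eps$ by \eqref{b1}, and \eqref{burgers} gives
\[
m_j'=\int\bigl(-\rho'(\partial_xw_j-z)+2\rho\,(\kappa_j+w_j)\partial_xw_j\bigr)\,dx .
\]
Let $\beta_j$ be the value of $m_j$ at the height of $\zeta$. The last identity and Poincar\'e's inequality give
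\[
\|\kappa_j+w_j-\beta_j\|_{L^2(Q)}\le C_R\bigl(\|\partial_xw_j\|_{L^2(Q)}+\|z\|_{L^2(Q)}\bigr).
\]
By Lemma \ref{local},
\[
\inf_{U'\in\mathcal S(\eps)}\|u(t)-U'\|_{L^2(Q)}^2\le C_R\iint_Q\Bigl(z^2+\sum_I(\partial_xw_I)^2\Bigr).
\]
Sum over $\zeta\in\mathbb Z^2$ and use \eqref{b1}.

\textbf{Proof of (ii).} Let $t_\nu\to+\infty$ and $\zeta_\nu\in\Omega_{t_\nu}$. It suffices to show that the infimum in (ii) tends to zero along a subsequence. Translate $z(t_\nu)$ and its Jost system so that $\zeta_\nu$ becomes the origin. Normalize $W_j^\nu(0,0)=1$, which only rescales the columns of $B$. By Lemma \ref{mono}, the translates $z^\nu$ tend to zero in $L^2_{\rm loc}$, and hence weakly in $L^2$.

By Lemma \ref{compact}, along a subsequence the Jost systems converge to a Jost system for the potential $0$. For such a system, \eqref{b1} forces $w_I=0$. So $w_I^\nu\to0$ in $L^2_{\rm loc}$, and also in $L^3_{\rm loc}$ by the $L^6$ bound.

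Let $\omega\in C_c^\infty(\R^2)$. Multiplying \eqref{burgers} by $\omega^2w$, with $w=w_{Kj}^\nu-w_K^\nu$, gives
\[
\iint\omega^2w_x^2\le C\iint\omega^2(z_K^\nu)^2+C_\omega\iint_{\supp\omega}(w^2+|w|^3).
\]
By induction on $|I|$, it follows that $\partial_xw_I^\nu\to0$ in $L^2_{\rm loc}$. Lemma \ref{local} with $\beta=\kappa$ proves (ii).

\textbf{Proof of (iii).} Let $(x,y)\notin\Omega_t$, $i<j$ and $a=(\kappa_i+\kappa_j)/2$. Put $\lambda=\sigma t-X_a>0$. We have
\[
X_{a\pm1}=X_a\pm2(y-12at)-12t<\sigma t,
\]
so $2|y-12at|\le\lambda+12t$. Hence $|x|+|y|\le C(t+\lambda)$, and \eqref{wall} gives
\[
\theta_j-\theta_i\le-d(\sigma t+\lambda)\le-c\,(t+|x|+|y|),
\]
with $c>0$ depending only on $\kappa$.

Let $I_-$ be the least element of $\M(B)$. By (F1), the same bound holds for $\theta_I-\theta_{I_-}$ whenever $I\in\M(B)$ and $I\ne I_-$. If $\eps_0$ is small, \eqref{phase2} then gives $1-\pi_{I_-}\le C_Be^{-c(t+|x|+|y|)/2}$ outside $\Omega_t$. By \eqref{variance},
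\[
|u-z_{I_-}|\le C(1-\pi_{I_-})\sum_I\bigl(1+w_I^2+|\partial_xw_I|\bigr).
\]
By \eqref{b1}, the right side tends to zero in $L^2(\R^2\setminus\Omega_t)$, and $\|z_{I_-}\|_{L^2}\le\eps$. This proves (iii).
\end{proof}

\appendix
\section{Appendix}\label{app}

\subsection{Well-posedness and weak continuity}\label{appwp}

Let $S(t)$ be the linear group, with symbol $e^{it(\xi^3-3\eta^2/\xi)}$. We use the following estimates from Bourgain's theory; see \cite{B} and \cite[Section 4]{MST}. There are $b>1/2$, $\vartheta>0$ and Hilbert spaces $\mathcal Y_T$, $0<T\le1$, such that
\begin{equation}\label{bourgain}
\begin{gathered}
\|S(t)\varphi\|_{\mathcal Y_T}\le C\|\varphi\|_{L^2},\\
\Bigl\|\int_0^tS(t-s)\bigl(F+\partial_x(fg)\bigr)\,ds\Bigr\|_{\mathcal Y_T}\le CT^\vartheta\bigl(\|F\|_{L^2([0,T]\times\R^2)}+\|f\|_{\mathcal Y_T}\|g\|_{\mathcal Y_T}\bigr).
\end{gathered}
\end{equation}
They are the restrictions to $[0,T]$ of a weighted $L^2$ space in the space-time Fourier variables. They embed, uniformly in $T$, in the usual space $X_T^{0,b}\subset C([0,T];L^2)$.

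The $\xi$-derivative of $\xi^3-3\eta^2/\xi$ is $3(\xi^2+\eta^2/\xi^2)$. Plancherel's theorem in $(t,y)$ therefore bounds $\partial_xS(t)\varphi$ and $\partial_x^{-1}\partial_yS(t)\varphi$ in $L^\infty_xL^2_{t,y}$. By Galilean invariance and transfer to $X^{0,b}_T$, we get the smoothing estimate
\begin{equation}\label{kato}
\|e^{-d|X_a|}f_x\|_{L^2([0,T]\times\R^2)}+\|e^{-|x|}\partial_x^{-1}f_y\|_{L^2([0,T]\times\R^2)}\le C\|f\|_{\mathcal Y_T}\qquad(a\in\R).
\end{equation}

\begin{proof}[Proof of Proposition \ref{wp}]
The equation for $v$ is $v_t+v_{xxx}+3\partial_x^{-1}v_{yy}=\partial_x(6Uv+3v^2)$. At a given point, order $[M]$ by the values of $\theta_j$, and let $I_*$ be the greatest element of $\M(A)$. By (F1), every other $I\in\M(A)$ satisfies $\theta_I\le\theta_{I_*}-\min_{i<j}|\theta_i-\theta_j|$. The derivatives of $\log\tau$ of order at least two are cumulants of the probability weights defined by \eqref{web}. Hence
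\[
|\partial^\alpha U|\le C_{\alpha,A}\sum_{i<j}e^{-|\theta_i-\theta_j|}.
\]
By \eqref{wall} and \eqref{kato}, $\|\partial_x(Uv)\|_{L^2([0,T]\times\R^2)}\le C\|v\|_{\mathcal Y_T}$. The same holds for derivatives of $U$, uniformly for initial times in a compact set.

Contraction with \eqref{bourgain} gives local existence, uniqueness and continuous dependence, with a time of existence depending only on $\|v_0\|_{L^2}$. Difference quotients give persistence of $H^k$ regularity. For smooth solutions, $\frac d{dt}\|v\|_{L^2}^2=6\iint U_xv^2$. By density this bounds $\|v\|_{L^2}$ on bounded time intervals, so the solution is global.
\end{proof}

\begin{lemma}\label{weak}
Let $z^\nu$ and $z$ be solutions on zero background with $z^\nu(0)\rightharpoonup z(0)$ in $L^2$. Then $z^\nu(t)\rightharpoonup z(t)$ for every $t$.
\end{lemma}

\begin{proof}
By conservation of the $L^2$ norm it suffices to treat a short interval $[0,T]$, on which $z^\nu$ is bounded in $\mathcal Y_T$. Let $\tilde z$ be a weak limit point in $\mathcal Y_T$. Along the corresponding subsequence, $z^\nu(t)\rightharpoonup\tilde z(t)$ for each $t$.

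For $\omega\in C_c^\infty(\R^2)$, estimate \eqref{kato} bounds $\omega z^\nu$ in $L^2_t\mathcal Z$, where $\mathcal Z$ is the space with Fourier weight
\begin{equation}\label{weight}
\mathfrak m(\xi,\eta)=\langle\xi\rangle+|\eta|/\langle\xi\rangle .
\end{equation}
Since $\mathfrak m\to\infty$ at infinity, the high frequencies of $\omega z^\nu$ are uniformly small in $L^2_{t,x,y}$. The low frequencies converge by dominated convergence. Thus $z^\nu\to\tilde z$ in $L^2_{\rm loc}$. So $\tilde z\in\mathcal Y_T$ solves the equation with datum $z(0)$, and $\tilde z=z$ by uniqueness.
\end{proof}

\subsection{Weighted estimates}

Suppose that $v_0$ and $\partial_x^{-1}v_0$ lie in $H^\infty$. Duhamel's formula gives $\partial_x^{-1}v\in C(\R;H^\infty)$. Let $n=\partial_x^{-1}v_y$, and let $\omega$ be a smooth bounded function of $X_a-ct$ with bounded derivatives. Integration by parts gives
\begin{equation}\label{katoid}
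\frac d{dt}\iint\omega v^2=-\iint\omega'\bigl(3v_x^2+3(n-2av)^2+cv^2+4v^3+6Uv^2\bigr)+\iint(\omega'''+6\omega U_x)v^2 .
\end{equation}

\begin{lemma}\label{lemdecay}
Let $v_0=\partial_x\varphi$ with $\varphi\in C_c^\infty$. Uniformly for $0\le t\le T$, each of the functions $F=v$, $n$, $v_t$ satisfies
\begin{equation}\label{decay}
|\partial^\alpha F|\le C_{\alpha,\gamma,\lambda}\,e^{-\gamma(x+\lambda|y|)_+}\qquad\text{for all }\alpha\text{ and all }\gamma,\lambda>0 .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{katoid} with $c=0$ and $\omega(s)=e^{\gamma s}/(1+\delta e^{\gamma s})$. This weight satisfies $\omega'\ge0$ and $\omega'+|\omega'''|\le C_\gamma\omega$. Since $v$ is bounded, Gronwall's inequality and the limit $\delta\to0$ bound $\iint e^{\gamma(x+2ay)}v^2$, for all $\gamma>0$ and $a\in\R$. Interpolation on unit squares with the $H^k$ bounds proves \eqref{decay} for $v$. It follows for $n$, which lies in $H^\infty$ and equals $-\int_x^\infty v_y$. The equation then gives it for $v_t$.
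\end{proof}

The next lemma is a monotonicity estimate of the type used by de Bouard and Martel \cite{dBM} and in \cite{MT}.

\begin{lemma}\label{mono}
There is $\eps_0>0$, depending only on $\kappa$, such that every solution on zero background with $\|z(0)\|_{L^2}\le\eps_0$ satisfies
\[
\lim_{t\to+\infty}\ \sup_{|a|\le a_0}\iint_{X_a\ge\sigma t/2}z(t)^2=0 .
\]
\end{lemma}

\begin{proof}
Assume first that $z(0),\partial_x^{-1}z(0)\in H^\infty$. Let $\omega(s)=(1+e^{-\gamma s})^{-1}$ with $\gamma^2=\sigma/16$, so that $|\omega''|\le\gamma\omega'$ and $|\omega'''|\le\gamma^2\omega'$. Evaluate $\omega$ at $X_a-\sigma t/8-x_0$. By \eqref{katoid} with $U=0$,
\[
\frac d{dt}\iint\omega z^2\le-D+4\iint\omega'|z|^3,\qquad D=\iint\omega'\Bigl(3z_x^2+3(n-2az)^2+\frac\sigma{16}z^2\Bigr).
\]
Put $f=\sqrt{\omega'}\,z$ and $g=\sqrt{\omega'}\,n$. Then $|f_y-g_x|\le C(|f|+|g|)$, so $\|\mathfrak m\hat f\|_{L^2}^2\le CD$, with $\mathfrak m$ as in \eqref{weight}. Since $1/\mathfrak m\in L^4(\R^2)$, the Hausdorff--Young inequality gives $\|f\|_{L^4}^2\le CD$. Hence $\iint\omega'|z|^3\le\|z\|_{L^2}\|f\|_{L^4}^2\le C\eps_0D$.

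For small $\eps_0$, the quantity $\iint\omega z^2$ is therefore nonincreasing. By Proposition \ref{wp} this extends to $L^2$ data. For a given $t$, take $x_0=\sigma t/4$. We obtain
\[
\iint_{X_a\ge\sigma t/2}z(t)^2\le2\iint\omega\bigl(x+2a_0|y|-\sigma t/4\bigr)z(0)^2,
\]
and the right side tends to zero by dominated convergence.
\end{proof}

\subsection{Positive solutions of the heat equation}

\begin{lemma}\label{positive}
Let $V\in C_b^\infty(\R^2)$, and let $\psi>0$ be a smooth solution of $L_V\psi=0$ or of $L_V^*\psi=0$. Assume that $\int_x^{x+1}|\partial_x\log\psi|\le K$ on every horizontal line. Then $\partial_x\log\psi$ and all its derivatives are bounded, in terms of $K$ and the $C^k$ norms of $V$.
\end{lemma}

\begin{proof}
By reflection assume $L_V\psi=0$. Fix $(x_0,y_0)$ and normalize $\psi(x_0,y_0)=1$. Then $|\log\psi(x,y_0)|\le K(1+|x-x_0|)$. Since $\psi$ grows at most exponentially in $x$, the comparison principle gives, for $s\ge0$,
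\[
e^{-s\|V\|_\infty}e^{s\partial_x^2}\psi(\cdot,y_0)\le\psi(\cdot,y_0+s)\le e^{s\|V\|_\infty}e^{s\partial_x^2}\psi(\cdot,y_0).
\]
So $\psi$ is bounded above and below on $[x_0-1,x_0+1]\times[y_0,y_0+2]$. Interior parabolic estimates bound its derivatives at $(x_0,y_0+1)$, which is an arbitrary point.
\end{proof}

\end{document}
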